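\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\def\reals{{\mathbb R}}
\def\eps{\varepsilon}
\def\K{{\cal K}}

\title{Near-optimal bounds for rich lenses in planar arrangements of circles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a family of pairwise non-overlapping $k$-rich lenses formed by $n$ circles has
$O\big(\frac{n^{4/3}}{k^2}(n/k^3)^\eps+\frac nk\big)$ members, and total degree
$O\big(\frac{n^{4/3}}{k}(n/k^3)^\eps+n\big)$, for any $\eps>0$. Apart from the factor $(n/k^3)^\eps$,
both bounds are tight for all $n$ and $k$. The main step is the case $k=2$, where the best previous
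exponent was $13/9$. The proof of this case is combinatorial and applies to arbitrary pseudo-parabolas.
It follows that $n$ circles can be cut into $O(n^{4/3+\eps})$ pseudo-segments, and that they have
$O(m^{2/3}n^{2/3}+m^{1/2}n^{5/6+\eps}+m+n)$ incidences with any $m$ points.
\end{abstract}

\section{Introduction}

Consider a set $C$ of $n$ circles in the plane. A \emph{lens} $\lambda_{p,q}(C')$ is specified by two
distinct points $p,q$ and a set $C'\subset C$ of at least two circles passing through both. Its
\emph{degree} is $|C'|$, and it is \emph{$k$-rich} if $|C'|\ge k$. On each circle of $C'$ the lens occupies
the shorter open arc between $p$ and $q$ (ties are broken by any fixed rule). Two lenses \emph{overlap} if
they occupy intersecting arcs of a common circle. For a family $\Lambda$ of lenses, $\deg(\Lambda)$ denotes
the sum of their degrees.

The problem of bounding the number of pairwise non-overlapping lenses goes back to Tamaki and
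Tokuyama~\cite{TT}, who obtained the bounds $O(n^{5/3})$ and $\Omega(n^{4/3})$ for pseudo-parabolas.
For circles, the upper bound was brought down to $O(n^{3/2}\log n)$ in \cite{ArS,ANPPSS,MT}, and Janzer,
Janzer, Methuku and Tardos~\cite{JJMT} removed the logarithm. Their bound $O(n^{3/2})$ is the best known
for pseudo-parabolas. Very recently, Chan and Zheng~\cite{CZ} obtained $O(n^{13/9+\eps})$ for circles and
for parabolas.

Rich lenses were studied by Ezra, Raz, Sharir and Zahl~\cite{ERSZ}, who showed that pairwise
non-overlapping $k$-rich lenses satisfy $\deg(\Lambda)=O\big(n(n/k^3)^{1/2}\log(n/k^3)+n\big)$. Their first
proof is a reduction to $k=2$, and when combined with \cite{CZ} it gives
$O\big(n(n/k^3)^{4/9+\eps}+n\big)$. We show that the correct exponent of $n/k^3$ is $1/3$.

\begin{theorem}\label{thm:main}
Let $\eps>0$ and $2\le k\le n$. Every family $\Lambda$ of pairwise non-overlapping $k$-rich lenses formed
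by $n$ circles in the plane satisfies
\[
|\Lambda|=O\left(\frac{n^{4/3}}{k^2}\Big(\frac n{k^3}\Big)^{\eps}+\frac nk\right)
\qquad\text{and}\qquad
\deg(\Lambda)=O\left(\frac{n^{4/3}}{k}\Big(\frac n{k^3}\Big)^{\eps}+n\right),
\]
with constants depending only on $\eps$. Conversely, for all $2\le k\le n$ there is such a family with
$|\Lambda|=\Omega(n^{4/3}/k^2+n/k)$, and hence with $\deg(\Lambda)=\Omega(n^{4/3}/k+n)$.
\end{theorem}

Most of the work concerns $k=2$, and no algebra is needed there. A family of \emph{pseudo-parabolas}
consists of graphs of continuous functions on $\reals$, any two of which meet at most twice and cross
wherever they meet. Two of them that cross twice form a lens, whose \emph{span} is the open interval
between the abscissae of the crossings. Two such lenses overlap if they share a curve and their spans
intersect.

\begin{theorem}\label{thm:pp}
For every $\eps>0$, a family of pairwise non-overlapping lenses formed by $n$ pseudo-parabolas has
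$O(n^{4/3+\eps})$ members.
\end{theorem}

If an average curve takes part in $d$ lenses, we have to show, roughly, that $n\ge d^3$. We color the curves
so that each lens has a red and a blue side, cut them into arcs, and group the arcs into clusters so that
each lens stays within a cluster. In Section~\ref{sec:refine} we show that cutting every arc into $M$ pieces
lets us shrink the clusters by a factor of $M^3$, provided that arcs of the same color in a cluster seldom
cross twice. This gives the exponent $4/3$ when each color class consists of pseudo-segments.

In Section~\ref{sec:two} we remove the proviso. Suppose that extremal configurations have
$n\approx d^\alpha$ with $\alpha<3$. A double crossing of two arcs of one color is itself a lens, so the
extremal bound limits the number of such crossings. Applying this bound within classes of similar curves,
we find that each cluster is a union of a few families with almost no internal double crossings. The
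exponent $4/3$ is available for each pair of these families. Consequently all double crossings become rare
at a slightly finer scale, and there the clusters shrink faster than extremality allows.
Section~\ref{sec:rich} deduces Theorem~\ref{thm:main}.

Several ingredients come from earlier work. Section~\ref{sec:rich} follows the first proof in \cite{ERSZ}.
Observation~\ref{obs:cross}, a binary hierarchy of slabs, and the counting of crossings slab by slab are
also used in \cite{CZ}. The sampling arguments are in the style of Clarkson and Shor~\cite{CS}. The passage
to classes of similar curves was suggested by the reduction of Pramanik and Seeger~\cite{PS} from the cone
to the parabola in Fourier analysis.

\medskip
\noindent\emph{Remarks.}\\
1. Theorem~\ref{thm:main} implies that $n$ circles can be cut into $O(n^{4/3+\eps})$ pseudo-segments, and
that $n$ points and $n$ circles have $O(n^{4/3+\eps})$ incidences; see Section~\ref{sec:inc}. Both exponents
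are optimal. The previous exponent for incidences was $61/45$~\cite{CZ}.

\medskip
\noindent 2. Replace every radius $\rho$ by $\sqrt{\rho^2+\eta^2}$, for a small $\eta>0$. Circles that were
tangent at a point $p$, with unit tangent vector $\tau$, now all pass through $p\pm\eta\tau$, and the
resulting lenses do not overlap. Hence $n$ circles, no three tangent at one point, have $O(n^{4/3+\eps})$
tangent pairs. This determines the exponent in Wolff's exact tangency problem (see \cite{ESZ,MO}).

\section{Preliminaries: Arcs, partners and clusterings}\label{sec:prelim}

Until the end of Section~\ref{sec:two}, all curves belong to a family of at most $n$ pseudo-parabolas. An
abscissa is \emph{generic} if no two curves meet there. A \emph{slab} is an interval $[x,x')$ with generic
endpoints, and an \emph{arc} is the part of a curve over a slab. In every set of arcs that we consider, the
arcs of any one curve are disjoint. Two arcs are \emph{partners} if they cross twice. Note that an arc has
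at most one partner on each other curve.

We begin by showing that when arcs have few partners, the pairs of partners can be covered economically by
small sets.

\begin{lemma}\label{lem:shallow}
Let $A$ be a set of curves and $T\ge1$ an integer. The line can be divided into $O(1+|A|/T)$ intervals so
that, in each interval, at most $4T$ curves appear among the $T$ lowest curves of $A$ at some generic
abscissa.
\end{lemma}
\begin{proof}
Sweep from left to right, and close the current interval as soon as at least $3T$ curves have appeared in it
among the $T$ lowest. At most $4T$ have then appeared. Sample each curve independently with probability
$p=1/(2T)$. The lower envelope of $s$ pseudo-parabolas changes at most $2s$ times, being a
Davenport--Schinzel sequence of order two (see \cite{Mat}). So the expected number of changes for the sample
is at most $|A|/T$. It suffices to show that each completed interval contains a change with probability at
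least $1/24$.

Let $A_0$ consist of the $2T$ lowest curves at the start of the interval. There are distinct curves
$u_1,\dots,u_T\notin A_0$ such that $u_j$ is among the $T$ lowest at some abscissa $x_j$ of the interval.
Consider the event that $u_j$ is sampled, that no other $u_i$ and no curve below $u_j$ at $x_j$ is sampled,
and that some curve of $A_0$ is sampled. At least $T$ curves of $A_0$ are above $u_j$ at $x_j$, so this
event has probability at least $p(1-p)^{2T}(1-(1-p)^T)\ge p/12$. These $T$ events are disjoint, and in each
of them the envelope passes from a curve of $A_0$ to $u_j$.
\end{proof}

\begin{lemma}\label{lem:cover}
Let $A$ and $B$ be sets of arcs, not necessarily disjoint, all with the same slab $J$. Let $T_1,T_2\ge1$ be
integers such that each arc of $B$ has at most $T_1$ partners in $A$, and each arc of $A$ has at most $T_2$
partners in $B$. Then the pairs of partners in $A\times B$ can be covered by products
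$A_j\times B_j\subset A\times B$ with $|A_j|\le4T_1$ and
\[
\sum_j|A_j|=O\Big(\big(|A|+\tfrac{T_1}{T_2}|B|\big)\log^2n\Big),\qquad
\sum_j|B_j|=O\Big(\big(|B|+\tfrac{T_2}{T_1}|A|\big)\log^2n\Big).
\]
\end{lemma}
\begin{proof}
Partners have the same vertical order at both ends of $J$. By symmetry, it suffices to cover the pairs
$(u,v)$ in which $u$ is above $v$ at both ends. Rank the arcs at each end. Two distinct ranks lie in opposite
halves of a unique dyadic interval. Hence the set of all pairs with $u$ above $v$ at both ends is a union of
products $A'\times B'$, with each arc involved in $O(\log^2n)$ of them.

Let $(u,v)\in A'\times B'$ be partners, and let $x\in J$ be generic with $u(x)<v(x)$. Every arc of $A'$ that
is below $u$ at $x$ is also a partner of $v$. So at $x$ the arc $u$ is among the $T_1$ lowest of $A'$, and
likewise $v$ is among the $T_2$ highest of $B'$. Apply Lemma~\ref{lem:shallow} to $A'$, and upside down to
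$B'$, and overlay the two subdivisions. Each of the $O(1+|A'|/T_1+|B'|/T_2)$ resulting intervals gives a
product with $|A_j|\le\min\{|A'|,4T_1\}$ and $|B_j|\le\min\{|B'|,4T_2\}$. Summing gives the lemma.
\end{proof}

\paragraph{Thinning.}
We work with sequences of instances in which $n\to\infty$. We write $X\lesssim Y$ for $X\le n^{o(1)}Y$, and
$X\approx Y$ for $X\lesssim Y\lesssim X$. The $o(1)$ terms are uniform over all arcs, slabs and clusters of
an instance. In Section~\ref{sec:refine} the $o(1)$ terms of each conclusion depend only on those of the
hypotheses, so the statements there can be applied to many clusters at once.

To \emph{thin} a set of $N\le n^{O(1)}$ objects is to pass to a subset of size $\gtrsim N$. By thinning we
can fix the value of any function that takes $n^{o(1)}$ values. By Markov's inequality, we can also ensure
that a nonnegative quantity with average $\lesssim X$ is $\lesssim X$ everywhere.

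Finally, given $\kappa=O(1)$ partitions of the set, we can \emph{regularize} them, that is, thin so that in
each partition all nonempty classes have $\approx$ the same size. To do so, first keep
$N'=\Omega(N/\log^\kappa n)$ objects whose original classes in the $i$th partition have sizes in a fixed
range $[s_i,2s_i)$, for each $i$. Then repeatedly delete any class of the $i$th partition, for any $i$, with
fewer than $s_iN'/(2\kappa N)$ surviving objects. At most $N/s_i$ classes of the $i$th partition are
involved, so at most $N'/2$ objects are deleted.

\paragraph{Clusterings.}
Let the curves be colored red and blue, and let $E$ be a nonempty set of pairwise non-overlapping lenses,
each formed by a red and a blue curve, with the red curve lower over the span. Give each lens a
\emph{mark}, a generic abscissa in its span, so that all marks are distinct.

\begin{observation}\label{obs:cross}
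If a blue curve $w$ forms lenses of $E$ with red curves $u\ne u'$, with marks $x,x'$, then $u(x)<u'(x)$ and
$u'(x')<u(x')$. In particular $u$ and $u'$ cross between $x$ and $x'$. The same holds with the colors
exchanged and the inequalities reversed.
\end{observation}
Indeed, $x$ is in the first span and not in the second, so $u(x)<w(x)<u'(x)$.

An arc \emph{carries} a lens if it lies on one of the two curves of the lens and its slab contains the mark.
A \emph{clustering} of $E$ is a set of arcs, partitioned into \emph{clusters}, such that every lens of $E$ is
carried by a red arc and a blue arc of the same cluster. These two arcs are called \emph{neighbors}. Arcs
that carry no lens are always dropped. The \emph{size} of a cluster is the number of its arcs, and its
\emph{weight} is the number of its lenses.

The clustering has \emph{type} $(d_R,d_B)$ if there are $\lesssim|E|/d_R$ red arcs, each carrying
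$\lesssim d_R$ lenses, and $\lesssim|E|/d_B$ blue arcs, each carrying $\lesssim d_B$ lenses. Thinning $E$
preserves the type. After we regularize the partitions of $E$ by red arcs and by blue arcs, these arcs carry
$\approx d_R$ and $\approx d_B$ lenses, respectively, and every cluster has type $(d_R,d_B)$ on its own.

A \emph{refinement} of a clustering is a clustering of a thinned set of lenses in which each cluster consists
of subarcs of the arcs of a single old cluster. A subarc has no more partners among the new arcs than its
parent had among the old ones, so upper bounds on numbers of partners pass to refinements.

\section{Refining a clustering: The case of few partners}\label{sec:refine}

Throughout this section $c>0$ is a constant. Our goal is the following statement.

\begin{proposition}\label{prop:split}
Consider a clustering of type $(d_R,d_B)$, with $d_R\ge n^c$, in which the clusters have weight $\lesssim m$
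and each red arc has $\lesssim T$ red partners in its cluster. For $1\le M\le d_B$, it has a refinement of
type $(d_R,d_B/M)$ whose clusters have weight $\lesssim m/M^2+Td_R$.
\end{proposition}

The value $T=0$ is allowed. We first derive the two consequences that we need.

\begin{corollary}\label{cor:cube}
Consider a clustering of type $(d,d)$ in which the clusters have size $\lesssim t$ and each arc has
$\lesssim T$ partners of its own color in its cluster. If $1\le M\le d/n^c$, then it has a refinement of type
$(d/M,d/M)$ whose clusters have size $\lesssim t/M^3+T$.
\end{corollary}
\begin{proof}
Proposition~\ref{prop:split} gives type $(d,d/M)$ and weights $\lesssim td/M^2+Td$. Reflect the plane in the
$x$-axis, exchange the colors, and apply it again. We get type $(d/M,d/M)$ and weights
$\lesssim td/M^4+Td/M$. After regularizing, every arc carries $\approx d/M$ lenses.
\end{proof}

\begin{corollary}\label{cor:segments}
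Suppose that every lens of $E$ is carried by a red and a blue arc from a set of $s$ arcs, in which no two
arcs of the same color are partners. Then $|E|=O(s^{4/3+\eps})$ for every $\eps>0$.
\end{corollary}
\begin{proof}
Otherwise there are instances with $n=s\to\infty$ and $d:=|E|/s\ge s^{1/3+\eps}$. Cut the arcs into $O(s)$
subarcs, each carrying at most $\lceil d\rceil$ lenses, and put them all in one cluster.
Corollary~\ref{cor:cube}, with $T=0$ and $M=s^{1/3+\eps/2}$, yields a nonempty cluster of size
$\lesssim s^{-3\eps/2}$, which is absurd.
\end{proof}

The proof of Proposition~\ref{prop:split} combines two special cases. In the first, the blue arcs are long
compared with the red ones.

\begin{lemma}\label{lem:long}
Consider a single cluster of weight $m$ and type $(d_R,d_B)$, with $d_R\ge n^c$. Suppose that the arcs lie
over a union of disjoint slabs, that each red arc lies over just one of them, and that the marks of each blue
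arc fall in $\lesssim M$ slabs, with $\lesssim d_B/M$ marks in each. Then, by cutting the blue arcs at the
slab boundaries and discarding at most $m/4$ lenses, we can obtain a refinement of type $(d_R,d_B/M)$ whose
clusters have weight $\lesssim m/M^2$, each cluster lying over one slab.
\end{lemma}
\begin{proof}
Let $b\lesssim m/d_B$ be the number of blue arcs. For a blue arc $w$ and a slab $J$, let $\chi(w,J)$ be the
number of blue arcs whose curve crosses the curve of $w$ over $J$. Then $\sum_J\chi(w,J)\le2b$. Give each
lens the value $\chi(w,J)$, where $w$ is its blue arc and $J$ contains its mark. The average value is
$\lesssim b^2d_B/(Mm)\lesssim b/M$. So after discarding at most $m/8$ lenses, all values are at most some
$\tau\lesssim b/M$. Since $d_R\ge n^c$, some red arc still has two neighbors, and
Observation~\ref{obs:cross} shows that $\tau\ge1$.

For each slab $J$, rank all $b$ blue arcs by the heights of their curves at the left end of $J$, breaking ties
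arbitrarily. Let $w,w'$ be neighbors of a red arc over $J$. By Observation~\ref{obs:cross}, their curves
occur in both vertical orders over $J$. Hence the curve of every arc ranked between them crosses one of them
over $J$, and their ranks differ by at most $2\tau+1\le3\tau$.

Divide the ranks into blocks of length $\lceil24\tau\rceil$ with a random offset. The neighbors of a given
red arc fail to lie in one block with probability at most $1/8$. So for some offset we lose at most $m/8$
lenses by discarding the red arcs for which this happens. Now form one cluster for each slab and block. It
has $\lesssim b/M$ blue subarcs, each carrying $\lesssim d_B/M$ lenses.
\end{proof}

In the second case the blue arcs are short. It will matter that each red arc has lenses on both sides of a
common abscissa, and we keep track of this by handling lenses two at a time.

\begin{lemma}\label{lem:short}
Consider a single cluster of weight $m$ and type $(d_R,d_B)$, and generic abscissae $x_0<x_1<x_2$. Suppose
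that every red arc has slab $[x_0,x_2)$ and has $\lesssim T$ red partners, and that every blue arc is either a
\emph{left} arc, lying over $[x_0,x_1)$, or a \emph{right} arc, lying over $[x_1,x_2)$. Suppose also that the
lenses are partitioned into \emph{couples}, each consisting of a left lens and a right lens carried by the
same red arc. Then for $1\le M\le d_B$ there is a refinement of type $(d_R,d_B/M)$ whose clusters have weight
$\lesssim m/M^2+Td_R$.
\end{lemma}
\begin{proof}
Cut each blue arc into $\lesssim M$ \emph{pieces}, each carrying at most $\lceil d_B/M\rceil$ lenses. The
pieces will be the new blue arcs, so the type will be as claimed. Call a piece $\sigma$ \emph{bad} if there is
a red arc $v_\sigma$ such that at least one hundredth of the neighbors of $\sigma$ are partners of
$v_\sigma$. Otherwise call it \emph{good}.

\medskip
\noindent{\bf Case 1}: The bad pieces carry at least $m/4$ lenses.\\
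Keep only the lenses $(u,\sigma)$ in which the piece $\sigma$ is bad and the red arc $u$ is a partner of
$v_\sigma$. Regularize their partitions according to $u$ and according to $v_\sigma$. Let $A$ and $B$ be the
sets of arcs that still occur as $u$ and as $v_\sigma$, respectively. Each arc of $A$ accounts for
$\approx m/|A|$ lenses, and each arc of $B$ for $\approx m/|B|$ lenses.

Let $T_1\lesssim T$ be the maximum number of red partners of a red arc. The number of pairs of partners in
$A\times B$ is between $|A|$ and $T_1|B|$. Put $T_2=\lceil2T_1|B|/|A|\rceil\approx T_1|B|/|A|$. At least half
of the arcs of $A$ have at most $T_2$ partners in $B$; discard the others, with their lenses.
Lemma~\ref{lem:cover} now gives products $A_j\times B_j$ with
\[
|A_j|\le4T_1,\qquad \sum_j|A_j|\lesssim|A|,\qquad \sum_j|B_j|\lesssim|B|.
\]
On average over the lenses $(u,\sigma)$, the arc $u$ lies in $\lesssim1$ sets $A_j$ and the arc $v_\sigma$ in
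$\lesssim1$ sets $B_j$. Thin so that this holds for every lens. Let each $u\in A$ choose at random an index
$j$ with $u\in A_j$, and independently let each $v\in B$ choose an index $j$ with $v\in B_j$. For each lens,
the choices of $u$ and $v_\sigma$ agree with probability $\gtrsim1$. Fix choices for which they agree on
$\gtrsim m$ lenses, and keep only those. The $j$th cluster consists of the arcs $u$ that chose $j$ and the
pieces $\sigma$ for which $v_\sigma$ chose $j$. Its weight is $\lesssim Td_R$.

\medskip
\noindent{\bf Case 2}: The bad pieces carry fewer than $m/4$ lenses.\\
Represent a red arc $u$ by the integer point $(\xi(u),\zeta(u))$, where $\xi(u)$ and $\zeta(u)$ are its ranks
from below among the red arcs at $x_0$ and at $x_1$. For a good piece $\sigma$ with $g$ neighbors, remove, in
each of the two coordinates, the $\lceil g/100\rceil-1$ largest and the $\lceil g/100\rceil-1$ smallest
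neighbors. The rest form the \emph{core} of $\sigma$, which contains at least $96$ percent of the neighbors.

Let $\sigma,\sigma'$ be good pieces of one blue arc, with $\sigma$ to the left of $\sigma'$, and let $u,u'$
belong to their respective cores. We claim that
\begin{equation}\label{eq:monotone}
\xi(u)<\xi(u'),\qquad\text{and}\qquad
\begin{cases}\zeta(u)>\zeta(u')&\text{for a left arc,}\\ \zeta(u)<\zeta(u')&\text{for a right arc.}\end{cases}
\end{equation}
Indeed, a neighbor of $\sigma$ that is not a partner of $u'$ crosses $u'$ exactly once over $[x_0,x_2)$. By
Observation~\ref{obs:cross} it does so from below, between the two marks, so it satisfies
\eqref{eq:monotone} in place of $u$. If $u$ violated one of the inequalities, then so would at least $g/100$
neighbors of $\sigma$. All of them would be partners of $u'$, and $\sigma$ would be bad.

Thus the bounding rectangles of the cores form a strictly decreasing chain along each left arc, and a
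strictly increasing chain along each right arc. Discard every couple with a lens whose piece is bad or whose
red arc is outside the core of its piece. At least $m/2-m/4-m/25$ couples remain.

Divide each bounding rectangle into $O(\log^2n)$ products of dyadic integer intervals, and number these
smaller rectangles. Thin the couples so as to fix, for the left lens and for the right lens, the number and
the dimensions of the smaller rectangle containing the red arc. Each piece now has a single dyadic rectangle
containing all its remaining neighbors. All left pieces have rectangles of the same dimensions, and so do all
right pieces.

Call \emph{primary} a side (left or right) whose rectangles have the smaller $\xi$-width, and call the other
side \emph{secondary}. The primary rectangles are cells of one dyadic grid. Regularize the partition of the
couples by the cell containing the red arc, so that each occupied cell holds $\approx\mu$ couples. Keep the
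primary lenses, and let each cell define a cluster, consisting of the red arcs in the cell and the primary
pieces having it as their rectangle. These clusters have weight $\approx\mu$, and it remains to show that
$\mu\lesssim m/M^2$.

Some secondary blue arc still takes part in $\gtrsim d_B$ couples, and these involve $\gtrsim M$ of its
pieces. Choose one couple from each of these pieces. Their red arcs lie in distinct cells, because the
secondary rectangles along the arc have disjoint dyadic $\xi$-projections, each at least as wide as a cell.
No primary blue arc has two of these cells among its rectangles, for then two of the chosen red arcs would
form both an increasing and a decreasing pair.

On the other hand, a primary blue arc has at most one piece with a given cell as its rectangle, so it
contributes $\lesssim d_B/M$ couples to that cell. Each chosen cell is therefore used by $\gtrsim\mu M/d_B$
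primary blue arcs. There are $\lesssim m/d_B$ blue arcs altogether, so
$M\cdot\mu M/d_B\lesssim m/d_B$, as required.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:split}]
After regularizing the arcs we may treat each cluster separately. So consider one cluster, and let $m$ be its
weight. Take a slab over which all the arcs lie, and split it recursively into a complete binary tree of
slabs, of depth $O(\log n)$, so that every leaf contains at most one mark.

For a lens $e$ and a level $\ell$, count the lenses on the blue arc of $e$ whose marks lie in the same
level-$\ell$ slab as the mark of $e$, and round this number down to a power of $2^{\sqrt{\log n}}$. As $\ell$
varies we get a non-increasing sequence of length $O(\log n)$ with $O(\sqrt{\log n})$ possible values. There
are only $(\log n)^{O(\sqrt{\log n})}=n^{o(1)}$ such sequences. Thin so that all lenses have the same sequence
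$(g_\ell)$, and put $M_\ell=g_0/g_\ell$. Since $g_0\approx d_B$, the remaining marks of each blue arc fall in
$\lesssim M_\ell$ slabs of level $\ell$, with $\lesssim d_B/M_\ell$ marks in each. They therefore fall in
$\lesssim M_\ell$ slabs of level $\ell+1$ as well. Hence
$m\lesssim(m/d_B)\,M_\ell\,(d_B/M_{\ell+1})$, that is, $M_{\ell+1}\lesssim M_\ell$.

Regularize again, so that every red arc carries $\approx d_R$ lenses. The slab of a red arc is a union of
$O(\log n)$ slabs of the tree and parts of at most two leaves. One of these slabs contains $\gtrsim d_R$
marks of the arc. Descend from it to a leaf, always entering a child with at least half of the marks. All but
one of the marks are left behind in $O(\log n)$ siblings. Since $d_R\ge n^c$, we pass a slab $J$ both of whose
children contain $\gtrsim d_R$ marks of the arc. Shrink the arc to $J$, form $\gtrsim d_R$ disjoint couples
with one mark in each child, and discard its other lenses. Thin the couples so that $J$ has the same level
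$\ell$ for all red arcs.

If $M_\ell\ge M$, then the first level $\ell'\le\ell$ with $M_{\ell'}\ge M$ has $M_{\ell'}\approx M$, and
Lemma~\ref{lem:long}, applied to the slabs of level $\ell'$, completes the proof. Otherwise, apply
Lemma~\ref{lem:long} to the slabs of level $\ell$, with $M_\ell$ in place of $M$. At least half of the couples
stay intact, and we keep only these. Cut each new blue arc at the point separating the two children of its
level-$\ell$ slab. Then regularize the couples according to their red, left blue and right blue arcs. Each
cluster now has weight $\lesssim m/M_\ell^2$ and type $(d_R,d_B/M_\ell)$, and satisfies the hypotheses of
Lemma~\ref{lem:short}. That lemma, with $M/M_\ell$ in place of $M$, gives the required refinement.
\end{proof}

\section{Proof of Theorem~\ref{thm:pp}: Reduction to few partners}\label{sec:two}

Let $f(n)\le n^2$ be the maximum number of pairwise non-overlapping lenses formed by at most $n$
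pseudo-parabolas. Suppose that the theorem fails. Then
\[
\limsup_{n\to\infty}\frac{\log f(n)}{\log n}=1+\frac1\alpha\qquad\text{for some }1\le\alpha<3 .
\]
In particular,
\begin{equation}\label{eq:extremal}
f(s)\lesssim s^{1+1/\alpha}\qquad\text{uniformly for }s\le n .
\end{equation}
Put $d=n^{1/\alpha}$. Along a sequence $n\to\infty$ there are families of $n$ pseudo-parabolas with
$\approx nd$ pairwise non-overlapping lenses. By coloring the curves at random we can retain a quarter of the
lenses, forming a set $E$ as in Section~\ref{sec:prelim}.

We will twice use the fact that a binomial variable $s$ with mean $z$ satisfies
\begin{equation}\label{eq:moment}
{\mathbb E}\,s^{1+\theta}\le({\mathbb E}\,s)^{1-\theta}({\mathbb E}\,s^2)^\theta\le z(1+z)^\theta
\qquad(0\le\theta\le1).
\end{equation}
The first use turns \eqref{eq:extremal} into a bound on numbers of partners.

\begin{lemma}\label{lem:partners}
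Given a set of arcs on $\nu\le n$ curves and an integer $T\ge1$, one can delete
$\lesssim\nu(\nu/T)^{1/\alpha}$ arcs so that every remaining arc has at most $T$ remaining partners.
\end{lemma}
\begin{proof}
We may assume that $T<\nu$. Let $H$ be a maximal set of pairs of partners in which each arc occurs at most
$T$ times, and delete the arcs that occur exactly $T$ times. There are at most $2|H|/T$ of them. By
maximality, all remaining pairs of partners belong to $H$. So it suffices to bound $|H|$.

Sample each curve independently with probability $p=1/(4T)$. Call a pair of $H$ \emph{isolated} if its two
curves are sampled, while the curves of all other arcs that $H$ pairs with its members are not. The latter
curves number at most $2T$ and differ from the former two, so a pair is isolated with probability at least
$p^2/2$. No arc is in two isolated pairs, so the isolated pairs form non-overlapping lenses of the sample. By
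\eqref{eq:extremal} and \eqref{eq:moment}, $p^2|H|\lesssim(\nu/T)^{1+1/\alpha}$.
\end{proof}

We now fix the constants
\[
\beta=3-\alpha,\qquad h=\lceil4/\beta\rceil,\qquad L=\lceil(9h+3)/\beta\rceil,\qquad S=400L^2,
\]
and put
\[
M=d^{1/S},\qquad r=M^{4L},\qquad d_i=d/M^i,\qquad t_i=(Md_i)^\alpha .
\]
Thus $M$ and $r$ are fixed positive powers of $n$, and $d_i\ge d^{1/2}\ge r^{19}$ for $i\le S/2$.

\paragraph{Classes of similar curves.}
Choose $\lceil r\rceil$ curves independently and uniformly at random, and draw a vertical line through each
of their crossings. The sampled curves and these lines divide the plane into open \emph{regions}. An unsampled
curve lies in the union of the regions, except at $O(r^2)$ \emph{special points}.

\begin{lemma}\label{lem:labels}
For some choice of the sample, the curves can be given \emph{labels} so that each label is used by
$O(n/r^{19})$ curves, and the curves meeting any one region use $\lesssim r^{18}$ labels.
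\end{lemma}
\begin{proof}
A region is determined, up to $O(1)$ choices, by at most six members of the sample, and no sampled curve
meets it. Given these members, a candidate region met by more than $20(n/r)\ln n$ curves avoids all the other
members with probability at most $n^{-10}$. By the union bound we may assume that every region is met by
$\lesssim n/r$ curves.

The \emph{zone} of a curve is the set of regions that it meets. We claim that there are $O(r^{18})$ zones.
For each open interval $I$ into which the vertical lines divide the $x$-axis, and each sampled curve $g$,
consider the test ``$u>g$ somewhere in $I$''. There are $O(r^3)$ such tests, and no four of them are shattered
by the curves $u$. Indeed, of two tests with the same $I$, one implies the other. For four tests with
distinct intervals, ordered from left to right, a curve passing only the first and third would cross three
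times a curve passing only the second and fourth. By the Sauer--Shelah lemma (see \cite{Mat}), the tests have
$O(r^9)$ patterns of outcomes. The same holds for the tests ``$u<g$ somewhere in $I$''. By continuity, $u$
meets the region over $I$ with floor $g$ and ceiling $g'$ exactly when $u>g$ somewhere in $I$ and $u<g'$
somewhere in $I$, where a missing floor or ceiling imposes no condition. The claim follows.

Divide the curves with a given zone into classes of size $\lceil n/r^{19}\rceil$, with at most one smaller
class, and give each class its own label. The curves meeting a region form a union of classes. Of these,
$\lesssim(n/r)/(n/r^{19})=r^{18}$ are full and $O(r^{18})$ are smaller.
\end{proof}

The point of the lemma is that a region sees only about a $1/r$ fraction of all the labels. Discard the
$O(nr)$ lenses that involve a sampled curve, and the $O(nr^2)$ lenses that have a special point on one of their
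two closed sides. This loss is negligible compared with $nd$, and both sides of each remaining lens lie in a
single region.

\paragraph{A sequence of clusterings.}
We construct clusterings $\K_0,\dots,\K_{S/2}$, each refining its predecessor, such that $\K_i$ has
$\approx nd$ lenses and type $(d_i,d_i)$, and the following hold.
\begin{itemize}
\item[(a)] Every cluster has size $\lesssim t_i$. For $i\ge12L$, every cluster lies in one region.
\item[(b)] Every arc has $\lesssim d_i^\alpha$ partners in $\K_i$, and $\lesssim d_i^\alpha/r^{19}$ partners
with its own label.
\item[(c)] For each color there is a number $q_i$ such that, in every cluster, the arcs of that color use
$\approx q_i$ labels, and $\lesssim t_i/q_i$ of them have any given label.
\end{itemize}
For $i=0$, cut the curves into $\lesssim n$ arcs, each carrying at most $\lceil d\rceil$ lenses, and form one
cluster; note that $n\le t_0$. For $i>0$, Corollary~\ref{cor:cube} applied to $\K_{i-1}$ gives clusters of
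size $\lesssim t_{i-1}/M^3+d_{i-1}^\alpha\lesssim t_i$. When $i=12L$ we also discard the $O(nr^2)$ arcs that
contain special points, which carry $\lesssim nr^2d_i=nd/r$ lenses, and we split the clusters according to the
regions containing their arcs. This gives (a).

Next apply Lemma~\ref{lem:partners} to all the arcs with $T=\lceil\Gamma d_i^\alpha\rceil$, and to the arcs
of each label with $T=\lceil\Gamma d_i^\alpha/r^{19}\rceil$. In total we delete
$\lesssim\Gamma^{-1/\alpha}nd/d_i$ arcs, carrying $\lesssim\Gamma^{-1/\alpha}nd$ lenses. For a sufficiently
large $\Gamma=n^{o(1)}$ this is at most half of the lenses, and we obtain (b).

Finally, regularize the partitions of the lenses by red arc, by blue arc, by cluster, by cluster and red
label, and by cluster and blue label. Each arc now carries $\approx d_i$ lenses, and all clusters have
$\approx$ the same weight, which is $\lesssim t_id_i$. For each color this weight is shared $\approx$ equally
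among the labels, and (c) follows.

\medskip
For each color we have $q_j\lesssim q_i$ when $j>i$, and $1\lesssim q_i\lesssim r^{18}$ when $i\ge12L$. So from
the index $12L$ on, the product of the red and blue values of $q_i$ decreases altogether by a factor
$\lesssim r^{36}=M^{144L}$. Among $144L$ consecutive blocks of $L$ steps there is thus one in which it
decreases by a factor $\lesssim M$. In other words, there are $i\ge12L$ and $j=i+L\le156L^2$ such that, for
both colors,
\begin{equation}\label{eq:stable}
q_j\lesssim q_i\lesssim Mq_j .
\end{equation}

\begin{lemma}\label{lem:gain}
The number of pairs of partners in $\K_j$ that have the same color and lie in the same cluster is
$\lesssim t_jM^{-3h}\cdot nd/d_j$.
\end{lemma}
\begin{proof}
Fix a color and consider only arcs of that color. Each arc of $\K_j$ is contained in a \emph{parent} arc of
$\K_i$. By (c), there is an integer $\Delta\approx t_j/q_j$ such that each cluster of $\K_j$ has at most
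$\Delta$ arcs with any one label. By (b), the number of partners that an arc of $\K_i$ has with its own label
is
\begin{equation}\label{eq:samelabel}
\lesssim\frac{d_i^\alpha}{r^{19}}\le\frac{t_jM^{3L}}{r^{19}}=\frac{t_j}{M^Lr^{18}}\lesssim\frac\Delta{M^L}.
\end{equation}
For large $n$ this number is at most $\Delta$. The bound \eqref{eq:samelabel} passes to the $\lesssim nd/d_j$
arcs of $\K_j$, and $L\ge3h$. So the pairs with equal labels are within the bound of the lemma.

Now fix a cluster of $\K_i$ and an ordered pair of distinct labels occurring in it. Let $A$ and $A'$ be the
sets of its arcs with these labels. Let $H$ be the set of pairs $(a,a')$ of partners that lie in a common
cluster of $\K_j$, have parents in $A$ and $A'$, respectively, and have $a$ below $a'$ between their crossings.
Each arc occurs in at most $\Delta$ pairs of $H$.

Sample each arc of $A\cup A'$ independently with probability $p=1/(8\Delta)$. Call $(a,a')\in H$
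\emph{isolated} if both of its parents are sampled, and none of the following arcs is:
\begin{itemize}
\item the parents of the other arcs that $H$ pairs with $a$ or with $a'$;
\item the partners in $A$ of the parent of $a$, and the partners in $A'$ of the parent of $a'$.
\end{itemize}
These are at most $4\Delta$ arcs. They differ from the two parents, because an arc has at most one partner on
each curve. So a pair is isolated with probability at least $p^2/2$.

No arc of $\K_j$ is in two isolated pairs, so the isolated pairs form pairwise non-overlapping lenses. These
lenses are carried by the parents of the isolated pairs, among which no two arcs of $A$, and no two arcs of
$A'$, are partners. We may therefore apply Corollary~\ref{cor:segments}, with $A$ in the role of red and $A'$
in the role of blue. It shows that there are $\lesssim s^{4/3}$ isolated pairs, where $s$ is the size of the
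sample. By (c) and \eqref{eq:stable}, the mean of $s$ is
\[
z=p(|A|+|A'|)\lesssim\frac{t_i/q_i}{t_j/q_j}\lesssim M^{\alpha L}.
\]
Using \eqref{eq:moment}, we get
\[
|H|\lesssim p^{-2}z(1+z)^{1/3}\lesssim\Delta M^{\alpha L/3}(|A|+|A'|).
\]
Sum this over all clusters of $\K_i$ and all ordered pairs of labels. Each of the
$\lesssim nd/d_i=M^{-L}nd/d_j$ arcs of $\K_i$ is counted $\lesssim q_i$ times, and $\Delta q_i\lesssim Mt_j$ by
\eqref{eq:stable}. The total is
\[
\lesssim t_jM^{1+\alpha L/3-L}\cdot\frac{nd}{d_j}=t_jM^{1-\beta L/3}\cdot\frac{nd}{d_j}
\le t_jM^{-3h}\cdot\frac{nd}{d_j}.\qedhere
\]
\end{proof}

Each arc of $\K_j$ carries $\lesssim d_j$ lenses. By Lemma~\ref{lem:gain} and Markov's inequality, we can
thus thin the lenses so that every arc has $\lesssim t_jM^{-3h}$ partners of its own color in its cluster.
Apply Corollary~\ref{cor:cube} with $M^h$ in place of $M$; this is allowed because $j+h\le S/2$. We obtain a
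clustering with $\approx nd$ lenses and of type $(d',d')$, where $d'=d_{j+h}$. Its clusters have size
\[
\lesssim t_jM^{-3h}=(d')^\alpha M^{\alpha-\beta h}\le(d')^\alpha/M .
\]
By \eqref{eq:extremal}, a cluster of size $s$ has weight $\lesssim s^{1+1/\alpha}\lesssim s\,d'M^{-1/\alpha}$.
The sizes add up to $\lesssim nd/d'$. Hence $nd\lesssim ndM^{-1/\alpha}$, which is impossible because $M$ is a
fixed positive power of $n$. This proves Theorem~\ref{thm:pp}.\qed

\section{Proof of Theorem~\ref{thm:main}: Reduction to pseudo-parabolas}\label{sec:rich}

We start with lenses of degree two.

\begin{lemma}\label{lem:circles}
A family of pairwise non-overlapping lenses of degree two formed by $n$ circles has $O(n^{4/3+\eps})$ members.
\end{lemma}
\begin{proof}
Discard the at most $4n$ lenses that have a closed arc containing the leftmost or rightmost point of its
circle. Each lens abuts at most four others along its two circles, so we can keep a fifth of the rest so that
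their closed arcs are disjoint on every circle. All these arcs have slopes in $(-\Theta,\Theta)$ for some
$\Theta$. Truncate every upper and lower semicircle at the points of slope $\pm\Theta$, and extend it along
its tangents there to a function on $\reals$.

For a circle with center $(a,b)$ and radius $\rho$, the two functions have derivatives
$\pm\psi((x-a)/\rho)$, where $\psi$ is one fixed monotone function. For two functions of the same kind, the
derivative of the difference has, weakly, the sign of an affine function. For two of opposite kinds it is
monotone. In either case the difference is monotone on each of two complementary half-lines. Hence, after
small generic vertical translations, the $2n$ graphs are pseudo-parabolas. The crossings at the vertices of
our lenses are transversal, so the lenses persist and remain non-overlapping. Now apply
Theorem~\ref{thm:pp}.
\end{proof}

Let $\Lambda$ be as in Theorem~\ref{thm:main}. As $|\Lambda|\le\deg(\Lambda)/k$, it is enough to bound
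$\deg(\Lambda)$, and so we may merge lenses with the same two vertices. If $k<8$, we split each lens of degree
$g$ into $\lfloor g/2\rfloor$ lenses of degree two and use Lemma~\ref{lem:circles}. Assume then that $k\ge8$,
and put $D=\lfloor k/8\rfloor$.

As in \cite{ERSZ}, represent the circle $x^2+y^2-2ax-2by-z=0$ by the point $(a,b,z)\in\reals^3$. The circles
through the two vertices of a lens $\lambda$ form a line $\ell_\lambda$. The next fact is from \cite{ERSZ}; we
include a short proof.

\begin{lemma}\label{lem:joint}
If a circle belongs to three lenses of $\Lambda$, then their lines have linearly independent directions.
\end{lemma}
\begin{proof}
Subtracting equations of circles identifies vectors in $\reals^3$ with affine functions on the plane. The
direction of the $i$th line corresponds to a function $\varphi_i$ vanishing on the chord of the $i$th lens. We
choose its sign so that, on the common circle, it is positive exactly on the arc occupied by that lens. The
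chords are distinct, so a nontrivial relation $\sum c_i\varphi_i=0$ would have all $c_i\ne0$, and we may
assume that $c_2,c_3>0$. At an endpoint of the first arc that is not on the second chord we have
$\varphi_1=0$, $\varphi_2<0$ and $\varphi_3\le0$, a contradiction.
\end{proof}

By the partitioning theorem of Guth and Katz~\cite{GK}, there is a nonzero polynomial $P$ of degree at most
$D$ such that each connected component of $\reals^3\setminus Z(P)$ contains $O(n/D^3)$ of our $n$ points. Let
$\Lambda_0$ consist of the lenses whose lines lie in $Z(P)$, and let $\Lambda_1=\Lambda\setminus\Lambda_0$.

For $\Lambda_0$ we use the argument for joints from \cite{KSS,Qui}. Repeatedly delete a circle that belongs to
at most two remaining lenses of $\Lambda_0$, or a lens with at most $D$ remaining circles. Suppose that
something survives. Let $Q$ be a nonzero polynomial of least degree vanishing on the surviving lines, so that
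$\deg Q\le D$. By Lemma~\ref{lem:joint}, $\nabla Q$ vanishes at every surviving point, and hence on every
surviving line. By minimality $\nabla Q\equiv0$, which is impossible. So everything is deleted, and
$\deg(\Lambda_0)\le2n+D|\Lambda_0|\le2n+\deg(\Lambda_0)/8$. Thus $\deg(\Lambda_0)=O(n)$.

The line of a lens of $\Lambda_1$ meets $Z(P)$ at most $D$ times and enters at most $D+1$ components. If the
lens has degree $g$, we can therefore find among its circles at least $(g-2D-1)/2\ge g/4$ disjoint pairs, each
within one component. All these pairs form non-overlapping lenses of degree two. If the components contain
$n_1,n_2,\dots$ points, Lemma~\ref{lem:circles} gives
\[
\deg(\Lambda_1)=O\Big(\sum_in_i^{4/3+\eps}\Big)=O\big(n(n/k^3)^{1/3+\eps}\big).
\]
This proves the upper bounds.

\paragraph{The lower bound.}
Taking $\lfloor n/k\rfloor$ far-apart pencils of $k$ circles gives $\Omega(n/k)$ lenses. This suffices unless
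$N=\lfloor n^{1/3}\rfloor$ exceeds a large constant times $k$. In that case we use the standard lattice example
for tangencies: take the circles with center $(a,b)$ and radius $\rho$, for $(a,b,\rho)\in\{1,\dots,N\}^3$.

There are $\Omega(N/k)$ primitive triples of positive integers with $x^2+y^2=z^2$ and $z\le N/(2k)$. For each
of them, the line in direction $(x,y,z)$ through any grid point of $[1,N/2]^3$ contains at least $k$ grid
points. So the grid contains $\Omega(N^3/k)$ disjoint $k$-term progressions with difference $(x,y,z)$. The
circles of one progression are all tangent at the point $(a,b)-\rho(x,y)/z$, and on a given circle different
triples give different points. The perturbation in Remark~2 of the introduction turns these tangencies into
$\Omega(N^4/k^2)$ pairwise non-overlapping $k$-rich lenses. This completes the proof of
Theorem~\ref{thm:main}.\qed

\section{Cutting and incidence bounds}\label{sec:inc}

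\subsection{Cutting into pseudo-segments}

The link between cuts and non-overlapping lenses is due to Tamaki and Tokuyama~\cite{TT}.

\begin{corollary}
Any $n$ circles, or any $n$ pseudo-parabolas, can be cut into $O(n^{4/3+\eps})$ open arcs, every two of which
meet at most once.
\end{corollary}
\begin{proof}
Cut the circles into open upper and lower semicircles. Lay the curves side by side on a line, so that each
lens becomes a union of two intervals. By a theorem of Kaiser~\cite{Kai}, a finite family of such sets with at
most $\nu$ pairwise disjoint members can be pierced by $3\nu$ points. Here $\nu=O(n^{4/3+\eps})$, by
Lemma~\ref{lem:circles} or Theorem~\ref{thm:pp}. Cut at these points.
\end{proof}

\subsection{Point-circle incidences}

\begin{theorem}
The number of incidences between $m$ points and $n$ circles in the plane is
\[
O\big(m^{2/3}n^{2/3}+m^{1/2}n^{5/6+\eps}+m+n\big).
\]
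\end{theorem}
\begin{proof}
We argue as in \cite{ERSZ}. On every circle with at least three of the points, join consecutive points by
arcs, omitting an arc if it is not shorter than a semicircle. The number of incidences exceeds the number of
edges of this multigraph by at most $2n$. The bundles of at least $k$ parallel edges are non-overlapping
$k$-rich lenses, so they contain $O(n^{4/3+\eps}/k+n)$ edges. By Sz\'ekely's crossing lemma~\cite{Sze}, a
multigraph with $m$ vertices, $e$ edges and multiplicities at most $k$ has either $e=O(km)$ or
$\Omega(e^3/(km^2))$ crossings. There are at most $n^2$ crossings, so the other edges number
$O(k^{1/3}m^{2/3}n^{2/3}+km)$. Take $k=\max\{2,\lceil\sqrt{n/m}\,\rceil\}$.
\end{proof}

For any fixed $\delta>0$ and $m\ge n^{1+\delta}$, the bound is $O(m^{2/3}n^{2/3}+m)$. This is tight, as one
sees by inverting an extremal configuration of points and lines.

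\subsection{Lens-circle incidences}

\begin{theorem}
Any $m$ pairwise non-overlapping lenses formed by $n$ circles have total degree $O(m^{1/2}n^{2/3+\eps}+n)$.
\end{theorem}
\begin{proof}
For every $k\ge2$, Theorem~\ref{thm:main} bounds the total degree by $km+O(n^{4/3+\eps}/k+n)$. Take
$k=\max\{2,\lceil n^{2/3}/m^{1/2}\rceil\}$, and use that $m=O(n^{4/3+\eps})$.
\end{proof}

The corresponding bound in \cite{ERSZ} is $O(m^{3/5}n^{3/5}\log^{2/5}(m^3/n^2)+n)$.

\section{Discussion}

\subparagraph*{The remaining factor.}
Theorem~\ref{thm:main} determines the exponents of $n$ and $k$ in the entire range, but we have not removed the
factor $(n/k^3)^\eps$. The proof loses a subpolynomial factor at every refinement, and as written it gives no
explicit dependence on $\eps$. The reduction in Section~\ref{sec:rich} loses only a constant, so a bound of
$O(n^{4/3})$ for $k=2$ would give the exact order of magnitude for every $k$. We do not know whether that
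bound holds.

\subparagraph*{Other curves.}
Sections~\ref{sec:prelim}--\ref{sec:two} use only the vertical orders of the curves and the fact that two
curves exchange places at most twice. They do not cover pseudo-circles that cannot be split into a bounded
number of graphs of functions. Nor do they cover algebraic curves of higher degree, for which
Observation~\ref{obs:cross} fails. It would be interesting to know whether the exponent $4/3$ persists in
either setting.

\end{document}
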